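\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spn}{span}

\title{The inducibility of long cycles and long paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1975 Pippenger and Golumbic conjectured that the cycle $C_k$ has inducibility $k!/(k^k-k)$ for every $k\ge5$. We prove this for all sufficiently large $k$. It was previously known for $k=5,6$, and in general up to a factor of $2$. We also prove that the $k$-vertex path has inducibility $k!/((k+1)^{k-1}-1)$ for all sufficiently large $k$. For both problems we determine the structure of the large extremal graphs and prove a stability theorem whose constants do not depend on $k$.
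\end{abstract}

\section{Introduction}

A \emph{copy} of a graph $H$ in a graph $G$ is a set of vertices inducing a graph isomorphic to $H$. Let $I(H,n)$ be the maximum number of copies of $H$ in an $n$-vertex graph. The \emph{inducibility} of a $k$-vertex graph $H$ is $\ind(H)=\lim_{n\to\infty}I(H,n)/\binom nk$.

A \emph{blow-up} of $C_m$ is a graph with a partition into parts $V_i$, $i\in\mathbb Z_m$, in which vertices of different parts $V_i,V_j$ are adjacent exactly when $i-j=\pm1$. The graphs inside the parts are arbitrary. It is \emph{balanced} if the part sizes differ by at most one. The \emph{iterated blow-up} on $m^r$ vertices is the balanced blow-up whose parts induce iterated blow-ups on $m^{r-1}$ vertices.

\paragraph{Previous results.}
Pippenger and Golumbic \cite{PG} used iterated blow-ups to show that $\ind(H)\ge k!/(k^k-k)$ for every $k$-vertex graph $H$. They conjectured that equality holds for $C_k$ when $k\ge5$, and proved this up to a factor of $2e$. The factor was lowered to $128e/81$ by Hefetz and Tyomkyn \cite{HT} and to $2$ by Kr\'al', Norin and Volec \cite{KNV}. The case $k=5$ was proved with flag algebras by Balogh, Hu, Lidick\'y and Pfender \cite{BHLP}. The case $k=6$ is due to Brandt, Lidick\'y and Pfender; see \cite{six}.

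For the $k$-vertex path $P_k$, the known general bounds are
\[
\frac{k!}{(k+1)^{k-1}-1}\le\ind(P_k)\le\frac{k!}{2(k-1)^{k-1}},
\]
and their ratio tends to $e^2/2$. The lower bound is due to Exoo \cite{Exoo} and comes from the iterated blow-up of $C_{k+1}$. The upper bound follows from the counting argument of \cite{PG}. Better constructions exist for $k=4,5$ \cite{EL}. To our knowledge, $\ind(P_k)$ was not known for any $k\ge4$.

Iterated blow-ups are known to be extremal for random graphs (Fox, Huang and Lee \cite{FHL}; see also Yuster \cite{Yuster}). Motivated by cycles and paths, Fox, Sauermann and Wei \cite{FSW} proved the analogous result for random abelian Cayley graphs with a few vertices deleted. Kiem and Wei \cite{KW} recently treated large Paley graphs of prime order. These proofs use a small set of vertices whose adjacencies distinguish all other vertices of $H$. Cycles and paths have no such set.

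\paragraph{New results.}

\begin{theorem}\label{thm:main}
There is $k_0$ such that for all $k\ge k_0$ and all $n$,
\[
I(C_k,n)\le\frac{n^k}{k^k-k},\qquad I(P_k,n)\le\frac{n^k}{(k+1)^{k-1}-1}.
\]
Consequently, for $k\ge k_0$,
\[
\ind(C_k)=\frac{k!}{k^k-k},\qquad \ind(P_k)=\frac{k!}{(k+1)^{k-1}-1}.
\]
\end{theorem}

We treat the two problems together. Throughout, $H$ is $C_m$ or $P_{m-1}$, and $h=|V(H)|$. We write $\kappa$ for the number of copies of $H$ in $C_m$, so $\kappa=1$ for the cycle and $\kappa=m$ for the path.

\begin{theorem}\label{thm:structure}
There are absolute constants $m_0,\eta,C>0$ such that the following hold for $m\ge m_0$.
\begin{itemize}
\item[(a)] Suppose $n\ge m^2$ or $m$ divides $n$. Every $n$-vertex graph with $I(H,n)$ copies of $H$ is a balanced blow-up of $C_m$ whose parts induce extremal graphs. In particular, if $n$ is a power of $m$, the iterated blow-up is the unique extremal graph and $I(H,n)=\kappa(n^h-n)/(m^h-m)$.
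\item[(b)] Let $2^{-m}\le\eps\le\eta$. Every $n$-vertex graph with at least $(1-\eps)\kappa(n/m)^h$ copies of $H$ can be turned into a blow-up of $C_m$ by deleting at most $C\eps n/m$ vertices and changing at most $C\eps(n/m)^2$ adjacencies.
\end{itemize}
\end{theorem}

For large $k$, the next corollary proves a conjecture of Grzesik and Kielak \cite{GK} and establishes the two values conjectured by Choi, Lidick\'y and Pfender \cite{CLP}.

\begin{corollary}\label{cor:other}
The following hold for all sufficiently large $k$.
\begin{itemize}
\item[(a)] A triangle-free graph on $n$ vertices has at most $(n/k)^k$ induced $k$-cycles.
\item[(b)] In oriented graphs, the directed cycle and the directed path on $k$ vertices have the same inducibilities as $C_k$ and $P_k$, respectively.
\item[(c)] In oriented graphs with no transitive triangle, the directed path on $k$ vertices has inducibility $k!/(k+1)^{k-1}$.
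\end{itemize}
\end{corollary}

We have not computed $k_0$, and the value given by our proof is very large. The Pippenger--Golumbic conjecture remains open for $7\le k<k_0$.

\paragraph{Outline.}
Give the host graph total vertex weight $m$, so that each part of the conjectured extremal graph has weight $1$. Section~\ref{sec:local} solves the problem for graphs that differ from a blow-up by a small absolute amount on this scale. Section~\ref{sec:entropy} uses entropy to show that a graph with bounded weighted degrees and many long induced paths differs from a blow-up by $o(m)$. The key point is that a typical induced path dominates one new unit of weight at each step, which is incompatible with the presence of shortcuts.

Symmetrization (Section~\ref{sec:sym}) bridges the two scales. An error of $o(m)$ leaves a few consecutive parts that are almost perfect. Starting from these, we move the weight continuously onto a single cycle while keeping the count nearly optimal. The local result shows that the distance to a blow-up cannot pass from large to small during this motion. Hence it was small at the start.

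The greedy counting in Section~\ref{sec:greedy} comes from \cite{PG}, in the probabilistic form used in \cite{KNV}. Weight shifting goes back to Zykov and to Motzkin and Straus. Using it to pass from local to global stability is an idea of \cite{NY,LPSS}. The final balancing of part sizes follows \cite{PG,FSW}.

\section{Weighted graphs and greedy counting}\label{sec:greedy}

From now on $m$ is sufficiently large. A \emph{weighted graph} is a finite graph $G$ on a vertex set $V$ with a function $\mu:V\to[0,\infty)$. Write $\mu(A)=\sum_{v\in A}\mu(v)$. The weighting is \emph{normalized} if $\mu(V)=m$. The \emph{degree} of $v$ is $\mu(N(v))$.

For a set or sequence $S$ of vertices, let $N(S)$ be the union of their neighbourhoods and $\mu^S$ the product of their weights. The \emph{weight} of a family of sets or sequences is the sum of $\mu^S$ over its members. An \emph{embedding} is a sequence $x=(x_1,\dots,x_h)$ of distinct vertices inducing $H$ in this order. Define
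\[
\Lambda_H(\mu)=\frac1\kappa\sum_{\text{copies }S}\mu^S=\frac1{2m}\sum_{\text{embeddings }x}\mu^x .
\]
The \emph{contribution} of a family of copies is its weight divided by $\kappa$. For an $n$-vertex graph with $\mu\equiv m/n$, the number of copies of $H$ is $\kappa(n/m)^h\Lambda_H$.

Let $\F$ be a family of sequences of length $r$. Suppose that $x_t\in B_t$ for every $x\in\F$ and every $t$, where the \emph{candidate set} $B_t$ depends only on $x_1,\dots,x_{t-1}$. Choosing each $x_t$ from $B_t$ with probability proportional to $\mu$ shows that
\begin{equation}\label{eq:greedy}
\sum_{x\in\F,\ \mu^x>0}\frac{\mu^x}{\prod_t\mu(B_t)}\le1 .
\end{equation}
Thus $\F$ has weight at most $\max_{x\in\F}\prod_t\mu(B_t)$. Since $b\le e^{b-1}$, the weights of $r$ disjoint sets of total weight at most $w$ have product at most $e^{w-r}$. We shall also use
\[
\varphi(b):=b-1-\log b\ \ge\ \frac{(b-1)^2}{2\max(b,1)}\qquad(b>0).
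\]

\begin{lemma}\label{lem:bounds}
There is an absolute constant $K\ge1$ such that the following hold whenever $\mu$ is normalized and $R$ is a set of at most four vertices.
\begin{itemize}
\item[(a)] The copies containing $R$ contribute at most $K\mu^R$. In particular $\Lambda_H\le K$, and the copies inside a set $A$ contribute at most $K(\mu(A)/m)^h$.
\item[(b)] If $\mu(A)\le2$, the copies containing $R$ and at least $s$ vertices of $A$ contribute at most $K2^{-s}\mu^R$.
\item[(c)] For $u\in R$ and any $j$, the embeddings containing $R$ with $x_j=u$ have weight at most $K\mu^R$.
\item[(d)] If $u$ has degree $d$, then $\partial\Lambda_H/\partial\mu(u)\le\frac12(1+d)^2e^{4-d}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu$ be any weighting, let $w=\nu(V)$, and let $d=\nu(N(u))$. For a path with $x_j=u$, expose the other vertices in the order $x_{j+1},\dots,x_h,x_{j-1},\dots,x_1$. Use the candidate sets
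\begin{equation}\label{eq:candidates}
B_t=\begin{cases}
N(x_j)&t=j\pm1,\\
N(x_{t-1})\sm N(x_j,\dots,x_{t-2})&t\ge j+2,\\
N(x_{t+1})\sm N(x_{t+2},\dots,x_h)&t\le j-2.
\end{cases}
\end{equation}
For a cycle we may assume $j=1$, and we use the same sets except that $B_m=N(u)$. In either case one or two candidate sets are $N(u)$. The others, at least $m-4$ in number, are pairwise disjoint and avoid $N(u)$. Hence
\begin{equation}\label{eq:rooted}
\sum_{x:\,x_j=u}\ \prod_{t\ne j}\nu(x_t)\le(1+d)^2e^{-d}e^{w-m+4}.
\end{equation}
Taking $\nu=\mu$ and summing over $j$ gives (d).

Now take $\nu=\mu+\one_R+\mu\one_A$, with $A=\emptyset$ for (a) and (c). Then $w\le m+6$, so the right side of \eqref{eq:rooted} is bounded by an absolute constant. Multiplying by $\nu(u)/(2m)$ and summing over $u$ shows that $\Lambda_H(\nu)$ is bounded too. For $S\supseteq R$ we have $\mu^S\le 2^{4-|S\cap A|}\mu^R\nu^S$, and also $\mu^S\le\mu^R\nu^{S\sm\{u\}}$ if $u\in R$. This gives (a), (b) and (c). The last assertion of (a) follows by homogeneity.
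\end{proof}

A \emph{module} of a graph is a vertex set to which each outside vertex is either completely adjacent or completely non-adjacent. We use the standard fact that $P_r$ for $r\ge4$ and $C_r$ for $r\ge5$ are \emph{prime}: their only module with at least two vertices is the whole vertex set.

\section{Graphs close to a blow-up}\label{sec:local}

A \emph{template} for a normalized weighted graph is a partition of $V$ into a set $Z$ and \emph{classes} $V_i$, $i\in\mathbb Z_m$. Empty sets are allowed. A pair $u\in V_i$, $v\in V_j$ with $i\ne j$ is \emph{wrong} if its adjacency in $G$ differs from that of $i,j$ in $C_m$. The \emph{wrong degree} of $u$ is the total weight of the vertices forming a wrong pair with $u$. Put
\[
a_i=\mu(V_i),\qquad \zeta=\mu(Z),\qquad \omega=\sum_{\{u,v\}\text{ wrong}}\mu(u)\mu(v),\qquad \sigma=\sum_i(a_i-1)^2 .
\]
Let $D(\mu)$ be the minimum of $\zeta+\omega+\sigma$ over all templates. For fixed $G$ this is a continuous function of $\mu$. It is the same function for both choices of $H$.

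Let $Q(a)$ be the value of $\Lambda_H$ on $C_m$ with weights $a=(a_1,\dots,a_m)$. With $\Pi=\prod_ia_i$, we have $Q(a)=\Pi$ for the cycle and $Q(a)=\frac1m\sum_i\Pi/a_i$ for the path. Finally put $a'=(a_1+\zeta,a_2,\dots,a_m)$, so that $\sum_ia_i'=m$.

\begin{proposition}\label{prop:local}
There are absolute constants $\delta,c\in(0,1)$ with the following property. If $D(\mu)\le\delta$, then there is a template with $\zeta+\omega+\sigma\le1/100$ and all wrong degrees at most $1/10$, such that the copies of $H$ not contained in a class contribute at most
\[
Q(a')-c(\zeta+\omega).
\]
\end{proposition}

\begin{proof}
Put $\gamma=1/(24K)$. In this proof $o(1)$ denotes a quantity that tends to zero uniformly as $\delta\to0$ and $m\to\infty$.

\emph{Choice of template.} Start with a template attaining $D(\mu)$. Move all vertices of wrong degree greater than $\gamma$ into $Z$, which then has weight at most $3\delta/\gamma$. Next consider the vertices of $Z$ that would have wrong degree at most $\gamma$ if added individually to a suitable class. Add all of them to such classes. The resulting template has $\zeta,\omega,\sigma=o(1)$ and satisfies:
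\begin{itemize}
\item[(T1)] every wrong degree is at most $\gamma+3\delta/\gamma\le2\gamma$;
\item[(T2)] every $z\in Z$ would have wrong degree greater than $\gamma$ in each class.
\end{itemize}
In particular $a_i=1+o(1)$ and $\Pi=\exp(-\zeta+O(\sigma))=1+o(1)$. Summing over unordered pairs of distinct wrong pairs $e,e'$ and using (T1) gives
\begin{equation}\label{eq:twowrong}
\sum_{\{e,e'\}}\mu^{e\cup e'}\le\omega^2/2+2\gamma\omega\le3\gamma\omega .
\end{equation}

\emph{Two observations.} Call a set \emph{clean} if it avoids $Z$ and contains no wrong pair. Call it \emph{transversal} if it avoids $Z$ and meets each class at most once. The intersection of a clean set with a class is a module of the graph it induces. So a clean set inducing a prime graph is transversal or lies in one class.

Let $s=\lceil\sqrt m\rceil$. A copy $S$ is \emph{crowded} if it has at least $s$ vertices in some class. A vertex $u\in S$ is \emph{central} if it has two neighbours in $S$ and every component of $G[S-u]$ has at least $s$ vertices. In a cycle every vertex is central.
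\begin{itemize}
\item[(O1)] If $S$ is not crowded, $u$ is central and $S-u$ is clean, then $S-u$ is transversal.
\item[(O2)] If $|R|\le2$, the copies $S\supseteq R$ that are crowded or have a non-central vertex in $R$ contribute $o(1)\mu^R$.
\end{itemize}
For (O1), each component is prime and does not lie in a class, so it is transversal. If vertices $y,y'$ of different components shared a class, a neighbour of $y$ in its component would also be adjacent to $y'$, which is impossible. For (O2), Lemma~\ref{lem:bounds}(b),(c) give the bound $O(m2^{-s}+s/m)\mu^R$.

Choose $T_i\in V_i$ independently with probabilities proportional to $\mu$, and let $T=\{T_1,\dots,T_m\}$. We divide the copies not contained in a class into four types.

\emph{Type 1: clean copies.} These are transversal. By inclusion--exclusion and \eqref{eq:twowrong}, the probability that $T$ contains a wrong pair is at least $(1-3\gamma-o(1))\omega\ge3\omega/4$. For the cycle, the contribution is $\Pi\,\P(T\text{ is clean})$. For the path it is
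\[
\frac1m\sum_i\frac{\Pi}{a_i}\,\P(T-T_i\text{ is clean}).
\]
If $T$ is not clean, then at least $m-2$ of the sets $T-T_i$ are not clean. So in both cases the contribution is at most $Q(a)-\omega/2$.

\emph{Type 2: copies containing two vertices of $Z$, or a vertex of $Z$ and a wrong pair, or two wrong pairs.} By Lemma~\ref{lem:bounds}(a) and \eqref{eq:twowrong}, these contribute at most
\[
K(\zeta^2+\zeta\omega+3\gamma\omega)\le o(1)\zeta+\omega/8 .
\]

\emph{Type 3: copies avoiding $Z$ with exactly one wrong pair $\{u,v\}$.} Suppose such a copy $S$ is not crowded and both $u$ and $v$ are central. By (O1), $S-u$ and $S-v$ are transversal. Since $u$ and $v$ lie in different classes, $S$ is transversal. Its $h$ classes induce $H$ in $C_m$, and $G[S]$ differs from that graph in exactly one pair. So $G[S]$ and $H$ have different numbers of edges, a contradiction. By (O2), this type contributes $o(1)\omega$.

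\emph{Type 4: copies with exactly one vertex $z\in Z$ and no wrong pair.} Fix $z$. By (O1) and (O2), apart from a contribution of $o(1)\mu(z)$, we may assume that $S-z$ is transversal and that $z$ has two neighbours in $S$. Let $B=\{j:T_j\in N(z)\}$. Say that $B$ is a \emph{twin pattern with centre $i$} if $B\sm\{i\}=\{i-1,i+1\}$. The centre is unique.

Given $T$, we count the sets $I\subseteq\mathbb Z_m$ for which $\{z\}\cup\{T_j:j\notin I\}$ is a copy of this kind. For the cycle, $B$ must be a twin pattern and $I$ must consist of its centre. For the path, $I=\{i,j\}$, and $B\sm I$ has exactly two elements, each adjacent in $C_m$ to $i$ or $j$. In particular $|B|\le4$, so there are at most $\binom{12}2$ choices in which both $i$ and $j$ are within distance one of $B$. If $j$, say, is farther from $B$, then $B$ is a twin pattern with centre $i$, and there are at most $m$ such choices.

Since $\prod_{j\notin I}a_j=1+o(1)$, in both cases the copies of Type 4 through $z$ contribute at most
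\[
(1-p+o(1))\mu(z),\qquad\text{where }p=\P(B\text{ is not a twin pattern}).
\]

We claim that $p\ge\gamma/200$. Let $p_i$ be the probability that $B$ is a twin pattern with centre $i$. The coordinates of $B$ are independent. By (T2), the expected number of coordinates $j\ne i$ at which $B$ differs from $\{i-1,i+1\}$ is at least $\gamma/2$. Hence $p_i\le e^{-\gamma/2}\le1-\gamma/3$.

Let $B'$ be an independent copy of $B$. Form $B''$ by taking each coordinate from $B$ or $B'$ according to independent fair coins. Then $B''$ has the same law as $B$. Suppose $B$ and $B'$ are twin patterns with different centres. They differ in at most six coordinates, at least one of which is not the centre of $B$. Changing only that coordinate of $B$ gives a set that is not a twin pattern. Therefore $p\ge2^{-6}\sum_{i\ne j}p_ip_j$, and
\[
1-2p\le\Big(\sum_ip_i\Big)^2\le\max_ip_i+64p\le1-\gamma/3+64p .
\]
This proves the claim.

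Together, the four types contribute at most
\[
Q(a)-(3/8-o(1))\omega+(1-\gamma/200+o(1))\zeta .
\]
As $Q(a')=Q(a)+(1+o(1))\zeta$, the proposition follows with $c=\gamma/400$.
\end{proof}

For this template, put $\sigma'=\sum_i(a_i'-1)^2$. All $a_i'$ lie in $[1/2,3/2]$ and they sum to $m$. Hence $\prod_ia_i'\le e^{-\sigma'/3}$ and $\frac1m\sum_i1/a_i'\le1+2\sigma'/m$. Since $\sigma'\le1$, it follows that
\begin{equation}\label{eq:Q}
Q(a')\le1-\sigma'/5 .
\end{equation}
The copies inside classes contribute at most $mK(2/m)^h\le2^{-m}$. Also $\sigma\le2\sigma'+2\zeta^2$, so $D(\mu)\le2\sigma'+2\zeta+\omega$. With $c_1=\min(c/2,1/10)$ we obtain
\begin{equation}\label{eq:gap}
D(\mu)\le\delta\quad\Longrightarrow\quad\Lambda_H(\mu)\le1+2^{-m}-c_1D(\mu).
\end{equation}

\section{Symmetrization}\label{sec:sym}

Put $\eta_0=c_1\delta/4$, and assume $2^{-m}\le\eta_0$.

\begin{lemma}\label{lem:continuity}
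Let $\mathcal K$ be a connected set of normalized weightings of a fixed graph, with $\Lambda_H\ge1-\eta_0$ on $\mathcal K$. If $D\le\delta$ at one point of $\mathcal K$, then $D\le\delta$ throughout $\mathcal K$.
\end{lemma}

\begin{proof}
By \eqref{eq:gap}, the continuous function $D$ takes no value in $(\delta/2,\delta]$ on $\mathcal K$.
\end{proof}

\begin{lemma}\label{lem:sym}
Let $\mu$ be normalized and let $A,B$ be disjoint vertex sets. Consider the copies of $C_m$ that have exactly one vertex in $A$ and exactly one in $B$, with these two vertices adjacent. If their weight is at least $1-\eta_0$, then $D(\mu)\le\delta$.
\end{lemma}

\begin{proof}
Each such copy has a unique cyclic labelling $(x_1,\dots,x_m)$ with $x_1\in A$ and $x_2\in B$. Let $\F_0$ be the family of these sequences. We choose vertices $v_1,\dots,v_m$ in turn, and write $\F_t$ for the set of members of $\F_0$ that start with $v_1,\dots,v_t$. We also change the weighting so that $\F_t$ has weight at least $1-\eta_0$ after step $t$.

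At step $t$, let $B_t=\{x_t:x\in\F_{t-1}\}$. Every $x\in\F_{t-1}$ has exactly one vertex in $B_t$. For $t\le2$ this is the hypothesis. For $t\ge3$, each vertex of $B_t$ is a neighbour of $v_{t-1}$ other than $v_{t-2}$, and the induced cycle $x$ has only one such vertex.

The weight of $\F_{t-1}$ is therefore a linear function of the weights on $B_t$. Choose $v_t\in B_t$ with the largest coefficient, and move all the weight of $B_t$ to $v_t$ along a line segment. The weight of $\F_{t-1}$ does not decrease, and at the end it equals the weight of $\F_t$. Throughout the motion, $\Lambda_{C_m}\ge1-\eta_0$.

After $m$ steps we have an induced cycle $v_1,\dots,v_m$ whose weights $a_i$ have product at least $1-\eta_0$. The template with $V_i=\{v_i\}$ has $\omega=0$ and
\[
\zeta+\sum_i\varphi(a_i)=-\log\prod_ia_i\le2\eta_0 .
\]
Thus all $a_i\le2$, and $\zeta+\sigma\le8\eta_0\le\delta$. Apply Lemma~\ref{lem:continuity}, with $H=C_m$, to the path of weightings just constructed.
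\end{proof}

\section{Approximate structure from entropy}\label{sec:entropy}

\begin{proposition}\label{prop:coarse}
Fix $\Delta\ge1$ and $\beta>0$. Consider a sequence of normalized weighted graphs with $m\to\infty$, all degrees at most $\Delta$, and $\Lambda_{P_{m-1}}\ge\beta$. Then $D(\mu)=o(m)$.
\end{proposition}

\begin{proof}
Here $h=m-1$, and implied constants may depend on $\Delta$ and $\beta$. Let $X=(X_1,\dots,X_h)$ be a random embedding of $P_h$ with $\P(X=x)=\mu^x/\tau$, where $\tau=2m\Lambda_{P_h}\ge2\beta m$. For a sequence $x$ and $t\ge2$, put
\[
A_t(x)=N(x_{t-1})\sm N(x_1,\dots,x_{t-2}).
\]
This depends only on $x_{<t}=(x_1,\dots,x_{t-1})$. Write $A_t=A_t(X)$. These sets are disjoint and have weight at most $\Delta$, and $X_t\in A_t$. Put
\[
A_{\le t}=A_2\cup\dots\cup A_t=N(X_{<t}),\qquad U=V\sm A_{\le h}.
\]
We shall use the $A_t$ as classes and $U$ as the set $Z$.

\medskip
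\emph{Step 1: each step of $X$ is nearly a greedy step.}
Let $\mathrm{KL}_t\ge0$ be the expected relative entropy of the law of $X_t$ given $X_{<t}$, with respect to the probability measure on $A_t$ proportional to $\mu$. For $t=1$ use $V$ in place of $A_t$. The chain rule gives
\[
\sum_{t=1}^h\mathrm{KL}_t=\log\frac m\tau+\E\sum_{t=2}^h\log\mu(A_t)
=\log\frac m\tau+2-\E\mu(U)-\E\sum_{t=2}^h\varphi(\mu(A_t)).
\]
Therefore
\begin{equation}\label{eq:budget}
\sum_t\mathrm{KL}_t+\E\mu(U)+\sum_{t\ge2}\E(\mu(A_t)-1)^2=O(1).
\end{equation}
For $2\le t\le h$ define
\[
\eps_t=\E\sum_v\big|\P(X_t=v\mid X_{<t})-\mu(v)\one[v\in A_t]\big| .
\]
Pinsker's inequality gives $\eps_t\le\sqrt{2\mathrm{KL}_t}+\E|\mu(A_t)-1|$. By \eqref{eq:budget} and Cauchy--Schwarz,
\begin{equation}\label{eq:eps}
\sum_t\eps_t=O(\sqrt m).
\end{equation}
The definition also gives $\E|\mu(A_t)-1|\le\eps_t$. Moreover, if $g:V\to[0,\Delta]$ is determined by $X_{<t}$, then
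\begin{equation}\label{eq:onestep}
\Big|\E g(X_t)-\E\sum_{v\in A_t}\mu(v)g(v)\Big|\le\Delta\eps_t .
\end{equation}

We need a version for several steps. For $2\le s\le j\le h$ and $x\in V^j$, put
\[
\lambda_s(x)=\P(X_{<s}=x_{<s})\prod_{t=s}^j\mu(x_t)\one[x_t\in A_t(x)] .
\]
Extending a signed measure by one factor $\mu(x_t)\one[x_t\in A_t(x)]$ multiplies its $\ell^1$-norm by at most $\Delta$. By induction on $j$,
\begin{equation}\label{eq:multistep}
\sum_{x\in V^j}\big|\lambda_s(x)-\P(X_{\le j}=x)\big|\le\Delta^{j-s}\sum_{t=s}^j\eps_t .
\end{equation}

\medskip
\emph{Step 2: few vertices have neighbours far apart on $X$.}
Let $J(v)=\{t:X_t\in N(v)\}$. Put $\spn(v)=\max J(v)-\min J(v)$, or $0$ if $J(v)$ is empty. We show that, for every positive integer $M$,
\begin{equation}\label{eq:tight}
\E\mu\{v:\spn(v)\ge M\}=O(m/\sqrt M+M).
\end{equation}

Fix $j$. Expose $X_j$ first, with candidate set $V$, and then use the candidate sets $B_t$ in \eqref{eq:candidates}. The $h-1$ sets $B_t$ have total weight at most $m+\Delta$. By \eqref{eq:greedy} and Jensen's inequality,
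\[
0\le\log\frac m\tau+\E\sum_{t\ne j}\log\mu(B_t)\le O(1)-\E\sum_{t\ne j}\varphi(\mu(B_t)).
\]
So $\sum_{t\ne j}\E(\mu(B_t)-1)^2=O(1)$. If $j+M\le h$, then $N(X_j,\dots,X_{j+M-1})=B_{j+1}\cup\dots\cup B_{j+M}$. By Cauchy--Schwarz, this set has expected weight at most $M+O(\sqrt M)$.

Now sum over all intervals $W$ of $M$ consecutive integers that meet $\{1,\dots,h\}$. Using the bound $\Delta M$ for the $O(M)$ intervals at the ends, we get
\[
\E\sum_W\mu\{v:J(v)\cap W\ne\emptyset\}\le mM+O(m\sqrt M+M^2).
\]
Every vertex outside $U$ is counted at least $M$ times. Every vertex of span at least $M$ is counted at least $2M$ times. Since $\E\mu(U)=O(1)$, \eqref{eq:tight} follows.

\medskip
\emph{Step 3: long edges are controlled by long spans.}
Put $f(v)=t$ for $v\in A_t$ and $f(v)=\infty$ for $v\in U$. For $M\ge2$, call an edge \emph{$M$-long} if its ends $u,v$ can be ordered so that $f(u)<\infty$ and $f(v)\ge f(u)+M$. Let $\Phi_M$ be the weight of these edges. We claim that
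\begin{equation}\label{eq:long}
\E\Phi_M=O\Big(\sqrt m+\sqrt{m\,\E\mu\{v:\spn(v)>M\}}\Big).
\end{equation}

Edges meeting $U$ have expected weight $O(1)$. For the others, apply \eqref{eq:onestep} with $g(v)=\mu(N(v)\cap A_{\le t-M})$ and sum over $t$. A vertex of $A_{\le t-M}$ adjacent to $X_t$ has span greater than $M$. Hence
\[
\E\Phi_M\le O(\sqrt m)+\E\sum_u\mu(u)\,|J(u)|\,\one[\spn(u)>M].
\]
By Lemma~\ref{lem:bounds}(a), $X$ contains a given set $R$ of one or two vertices with probability at most $K\mu^R/\beta$. Thus $\E|J(u)|^2\le K(\Delta+\Delta^2)/\beta$ for every $u$, and Cauchy--Schwarz gives \eqref{eq:long}. Together with \eqref{eq:tight}, this shows that
\begin{equation}\label{eq:longtail}
\limsup_{m\to\infty}\frac{\E\Phi_M}m=O(M^{-1/4}).
\end{equation}

\medskip
\emph{Step 4: shortcuts are rare.}
We prove that, for every fixed $L\ge3$,
\begin{equation}\label{eq:shortcut}
\E\mu\{v:\spn(v)=L\}=o(m).
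\end{equation}
A vertex of span $L$ lets us shorten the path. The shortened path dominates less weight, and the vertices it misses will force long edges.

Fix $M\ge2$ and put $r=LM$. For $s\ge2$ write $\ell=s-1+L$, and let $q_s$ be the expected weight of the vertices $y$ with $\min J(y)=s-1$ and $\max J(y)=\ell$. We must bound $\sum_sq_s$. Since $q_s\le\Delta$, the indices with $\ell+r+1>h$ contribute $O_{L,M}(1)$. Fix any other $s$, and put $e_s=\sum_{t=s}^{\ell+r+1}\eps_t$.

Let $\Omega$ be the set of pairs $(x,y)$ where $x=(x_1,\dots,x_{\ell+r})$ is an induced path and the first and last neighbours of $y$ on $x$ are $x_{s-1}$ and $x_\ell$. Give such a pair the mass $\rho(x,y)=\lambda_s(x)\mu(y)$. By \eqref{eq:multistep},
\begin{equation}\label{eq:qs}
q_s\le\rho(\Omega)+O_{L,M}(e_s).
\end{equation}
Since $L\ge3$, the vertex $y$ is not on $x$, and
\[
x^*=(x_1,\dots,x_{s-1},\,y,\,x_\ell,\dots,x_{\ell+r})
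\]
is an induced path with $s+r+1$ vertices. The pair $(x,y)$ is determined by $x^*$ and the omitted walk $x_s,\dots,x_{\ell-1}$, which starts in $A_s(x^*)$. Also
\begin{equation}\label{eq:switch}
\rho(x,y)=\lambda_s(x^*)\prod_{t=s}^{\ell-1}\mu(x_t).
\end{equation}
For a given $x^*$, the possible omitted walks have weight at most $\Delta^{L-1}$.

Call an induced path $p$ with $j$ vertices, $s\le j\le\ell+r$, \emph{regular} if
\[
\mu(N(p))-\mu(N(p_{<s}))=\sum_{t=s+1}^{j+1}\mu(A_t(p))
\]
is within $1/4$ of $j-s+1$. By Markov's inequality and \eqref{eq:multistep}, the irregular paths with $j$ vertices have $\lambda_s$-mass $O_{L,M}(e_s)$. Using the definition of $\rho$ for $x$, and \eqref{eq:switch} for $x^*$, we see that both paths are regular outside a subset of $\Omega$ of mass $O_{L,M}(e_s)$. When both are regular,
\[
\mu(N(x)\sm N(x^*))\ge(L+r-1/4)-(r+2+1/4)\ge1/2 .
\]
Every $w\in N(x)\sm N(x^*)$ is adjacent to an omitted vertex $x_i$. So $x_s,\dots,x_i,w$ is a walk with fewer than $L$ edges from $A_s(x^*)$ to $V\sm N(x^*)$.

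For a sequence $p$ of length $s+r+1$, let $\Psi_s(p)$ be the weight of all walks with fewer than $L$ edges from $A_s(p)$ to $V\sm N(p)$. Then $\Psi_s(p)\le L\Delta^L$. Sum $\rho(x,y)\mu(w)$ over the pairs with $x,x^*$ regular and over $w\in N(x)\sm N(x^*)$. The remaining omitted vertices $x_{i+1},\dots,x_{\ell-1}$ account for a factor of at most $\Delta^L$. By \eqref{eq:switch},
\[
\tfrac12\rho(\Omega)\le\Delta^L\sum_p\lambda_s(p)\Psi_s(p)+O_{L,M}(e_s).
\]
With \eqref{eq:multistep} and \eqref{eq:qs}, this gives
\[
q_s\le2\Delta^L\,\E\Psi_s(X_{\le s+r+1})+O_{L,M}(e_s).
\]

A walk counted by $\Psi_s(X_{\le s+r+1})$ starts at a vertex with $f=s$ and ends at one with $f>s+LM$. It therefore traverses an $M$-long edge in the direction of increasing $f$. Its first vertex determines $s$. The walks with fewer than $L$ edges that traverse such an edge have total weight at most $L^2\Delta^L\Phi_M$. Summing over $s$ and using \eqref{eq:eps}, we get
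\[
\sum_sq_s\le2L^2\Delta^{2L}\,\E\Phi_M+O_{L,M}(\sqrt m).
\]
The coefficient of $\E\Phi_M$ does not depend on $M$. Divide by $m$, let $m\to\infty$, and then let $M\to\infty$. By \eqref{eq:longtail}, this proves \eqref{eq:shortcut}.

\medskip
\emph{Step 5: the template.}
By \eqref{eq:tight} and \eqref{eq:shortcut}, $\E\mu\{v:\spn(v)>2\}=o(m)$. Hence $\E\Phi_2=o(m)$ by \eqref{eq:long}.

Let $e(A,B)$ denote the weight of the edges between disjoint sets $A$ and $B$. For $2\le t<h$, apply \eqref{eq:onestep} with $g(v)=\mu(N(v)\sm A_{\le t})$. Since $g(X_t)=\mu(A_{t+1})$, we obtain
\[
\E\,e(A_t,V\sm A_{\le t})\ge1-\eps_{t+1}-\Delta\eps_t .
\]
Every edge counted here joins $A_t$ to $A_{t+1}$ or is $2$-long. Therefore $\E\sum_te(A_t,A_{t+1})\ge m-o(m)$. On the other hand, $\E\sum_t\mu(A_t)\mu(A_{t+1})\le m+O(\sqrt m)$. So the non-edges between consecutive sets $A_t$ have expected total weight $o(m)$.

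Take $V_t=A_t$ for $2\le t\le m-1$, $V_1=V_m=\emptyset$ and $Z=U$. We have shown that $\E\omega=o(m)$, and \eqref{eq:budget} gives $\E(\zeta+\sigma)=O(1)$. Some outcome of $X$ therefore gives $\zeta+\omega+\sigma=o(m)$.
\end{proof}

\section{Stability}

\begin{theorem}\label{thm:stability}
There is an absolute constant $\eta>0$ such that, for all sufficiently large $m$, every normalized weighted graph with $\Lambda_H\ge1-\eta$ has $D\le\delta$.
\end{theorem}

\begin{proof}
Otherwise there is a sequence of normalized weighted graphs with $m\to\infty$, $\Lambda_H\ge1-o(1)$ and $D>\delta$. We may assume that $H$ is always the cycle or always the path.

\emph{Reduction to bounded degrees.} Let $\mathcal K$ be the connected component containing $\mu$ of the compact set of normalized weightings with $\Lambda_H\ge1-\eta_0$. Replace $\mu$ by a maximizer of $\Lambda_H$ on $\mathcal K$. By Lemma~\ref{lem:continuity}, we still have $D>\delta$. Since $\Lambda_H(\mu)>1-\eta_0$, the set $\mathcal K$ contains all normalized weightings near $\mu$. Thus $\mu$ is a local maximum.

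Delete the vertices of weight zero, which changes neither $D$ nor $\Lambda_H$. The partial derivatives of $\Lambda_H$ are now all equal. By Euler's identity,
\begin{equation}\label{eq:lagrange}
\frac{\partial\Lambda_H}{\partial\mu(v)}=\frac hm\Lambda_H\ge1-o(1)\qquad\text{for every }v.
\end{equation}
By Lemma~\ref{lem:bounds}(d), all degrees are at most $10$. Deleting the last vertex of an embedding of $C_m$ then shows that $\Lambda_{P_{m-1}}\ge\Lambda_{C_m}/10$. In both cases, Proposition~\ref{prop:coarse} gives a template with $\zeta+\omega+\sigma=o(m)$.

\emph{Good indices.} Call a pair \emph{faulty at $j$} if it has an end in $V_j$ and is either a wrong pair or an edge to $Z$. Let $b_j$ be $(a_j-1)^2$ plus the weight of these pairs. Then $\sum_jb_j\le\sigma+2\omega+10\zeta=o(m)$. So there is $\theta=o(1)$ such that all but $o(m)$ indices $i$ satisfy $b_{i-3},\dots,b_{i+3}\le\theta$. Call these indices \emph{good}. Their classes have total weight $m-o(m)$.

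Once a good index has been chosen, we relabel it $0$. Call a copy or embedding \emph{sound} if it contains no pair faulty at any of $-3,\dots,3$ and is not contained in a class. For $|j|\le3$, the intersection of a sound copy with $V_j$ is a module. By primeness we have:
\begin{itemize}
\item[(S)] For $|j|\le3$, a sound copy has at most one vertex in $V_j$. The neighbours of this vertex in the copy are exactly the vertices of the copy in $V_{j-1}\cup V_{j+1}$.
\end{itemize}

\emph{The cycle.} Choose any good index. By \eqref{eq:lagrange},
\[
\sum_S\mu^S|S\cap V_0|=a_0\Lambda_H\ge1-o(1).
\]
By Lemma~\ref{lem:bounds}(a), the unsound copies have weight $o(1)$, and $\sum_S\mu^S|S\cap V_0|^2=O(1)$. By Cauchy--Schwarz, the unsound copies account for $o(1)$ of the displayed sum. Hence the sound copies meeting $V_0$ have weight at least $1-o(1)$. By (S), each has exactly one vertex in $V_0$ and exactly one in $V_1$, and these are adjacent. Lemma~\ref{lem:sym} gives $D\le\delta$, a contradiction.

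\emph{The path.} We show that enough paths close up into $m$-cycles. The embeddings have total weight at least $(2-o(1))m$. By Lemma~\ref{lem:bounds}(c), those starting outside the good classes have weight $o(m)$. So we can choose the good index $0$ such that the embeddings with $x_1\in V_0$ have weight at least $2-o(1)$.

For $|R|\le2$, summing Lemma~\ref{lem:bounds}(c) over the possible first vertices gives
\begin{equation}\label{eq:start}
\sum_{x:\ x_1\in V_0,\ R\subseteq x}\mu^x\le K(a_0+2)\mu^R .
\end{equation}
The embeddings inside $V_0$ have weight at most $2mK(2/m)^h$. So the unsound embeddings starting in $V_0$ have weight $o(1)$. After reflecting the indices if necessary, the family $\F$ of sound embeddings with $x_1\in V_0$ and $x_2\in V_1$ has weight at least $1-o(1)$.

No member of $\F$ meets $V_{-1}$, since $x_1$ has only one neighbour on the path. Let $\F'$ consist of the members that meet $V_{-2}$. By (S), such a path has exactly one vertex in $V_{-2}$, and that vertex has at most one neighbour on the path. It must be $x_h$.

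For $\F$ we can use the candidate sets $B_1=V_0$ and $B_t=A_t(x)\sm(V_0\cup V_{-1})$ for $t\ge2$. They are disjoint and avoid $V_{-1}$. So under any weighting $\nu$, the family $\F$ has weight at most $\exp(\nu(V\sm V_{-1})-h)$. Fix $\alpha\in(0,1)$, and obtain $\nu$ from $\mu$ by multiplying the weights on $V_{-2}$ by $1-\alpha$. Then
\[
\sum_{x\in\F}\mu^x-\alpha\sum_{x\in\F'}\mu^x\le\exp(1-a_{-1}-\alpha a_{-2})=e^{-\alpha}+o(1).
\]
Thus $\F'$ has weight at least $(1-e^{-\alpha})/\alpha-o(1)$. As $\alpha$ can be arbitrarily small, its weight is at least $1-o(1)$.

The pairs $(x,y)\in\F'\times V_{-1}$ therefore have weight at least $1-o(1)$. By \eqref{eq:start}, those in which $y$ and a vertex of $x$ form a pair faulty at $-1$ have weight $O(\theta)$. In each remaining pair, the neighbours of $y$ on $x$ are exactly $x_1$ and $x_h$, so we obtain a copy of $C_m$. Distinct pairs give distinct copies. Each copy has exactly one vertex in $V_0$ and exactly one in $V_1$, and these are adjacent. Lemma~\ref{lem:sym} again gives $D\le\delta$, a contradiction.
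\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda^*$ be the supremum of $\Lambda_H$ over all normalized weighted graphs. Then $1\le\Lambda^*\le K$. Consider any such graph with $\Lambda_H\ge1-\eta$. By Theorem~\ref{thm:stability}, Proposition~\ref{prop:local} applies. Using \eqref{eq:Q}, and homogeneity inside the classes, we get
\[
\Lambda_H\le1-\sigma'/5+\Lambda^*m^{-h}\sum_i(a_i')^h .
\]
The $a_i'$ sum to $m$ and are at most $2$, so Taylor's theorem gives $\sum_i(a_i')^h\le m+h^22^h\sigma'$. As $Kh^2(2/m)^h\le1/5$, it follows that $\Lambda_H\le1+\Lambda^*m^{1-h}$. Taking the supremum gives $\Lambda^*\le1/(1-m^{1-h})$. Hence
\[
I(H,n)\le\frac{\kappa n^h}{m^h-m}.
\]
These are the two stated bounds, with $m=k$ for the cycle and $m=k+1$ for the path. For $n=m^r$, the iterated blow-up has
\[
\sum_{j=0}^{r-1}m^j\kappa\Big(\frac n{m^{j+1}}\Big)^h=\frac{\kappa(n^h-n)}{m^h-m}
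\]
copies. This gives the inducibilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Use the weighting $\mu\equiv m/n$. For (b), Theorem~\ref{thm:stability} and \eqref{eq:gap} give $D\le2\eps/c_1$. Take a template attaining $D$, delete $Z$ and correct the wrong pairs.

For (a), a balanced blow-up on $n$ vertices has $\sigma\le1/m$, and so $\Lambda_H\ge1-O(1/m)$. Hence Theorem~\ref{thm:stability} and Proposition~\ref{prop:local} apply to any extremal graph $G$. Form a blow-up with parts $V_1\cup Z,V_2,\dots,V_m$, keeping each $G[V_i]$. Its value of $\Lambda_H$ exceeds that of $G$ by at least $c(\zeta+\omega)$. Therefore $\zeta=\omega=0$, and $G$ is a blow-up.

Write $n_i=|V_i|$ and $I(j)=I(H,j)$. By primeness, every copy in a blow-up is transversal or lies in a part. So each $G[V_i]$ is extremal, and
\[
I(n)=\kappa Q(n_1,\dots,n_m)+\sum_iI(n_i).
\]
It remains to show that the parts are balanced. Deleting a vertex in the fewest copies, or cloning a vertex in the most copies, gives
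\[
\frac h{j-1}I(j-1)\le I(j)-I(j-1)\le\frac hjI(j).
\]
We also know that $I(j)\le\kappa K(j/m)^h$. For $3\le j\le2n/m$ it follows that
\begin{equation}\label{eq:second}
I(j)-2I(j-1)+I(j-2)\le\frac hj\big(I(j)-I(j-2)\big)\le\frac{3h^2}{j^2}I(j)<\frac\kappa2\Big(\frac nm\Big)^{h-2}.
\end{equation}

Suppose $n_p\ge n_q+2$. Replace these sizes by $n_p-1$ and $n_q+1$, with extremal graphs inside the new parts. The polynomial $Q$ is symmetric, homogeneous, and affine in each variable. Since $\sigma\le1/100$, we have $\partial_p\partial_qQ(a)\ge1/2$. So the term $\kappa Q$ increases by at least
\[
(n_p-n_q-1)\,\frac\kappa2\Big(\frac nm\Big)^{h-2}.
\]
The decrease in $\sum_iI(n_i)$ is the sum of the left side of \eqref{eq:second} over $n_q+2\le j\le n_p$, which is strictly smaller. This contradicts extremality. The statement for powers of $m$ follows by induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:other}]
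An induced directed cycle or path is an induced cycle or path of the underlying graph. In the iterated blow-up of the directed $m$-cycle, every copy of $H$ is directed. This proves (b).

For (a) and (c), we show that there are at most $\kappa(n/m)^h$ copies of the relevant kind. Otherwise the underlying graph has $\Lambda_H>1$, so Theorem~\ref{thm:stability} and Proposition~\ref{prop:local} apply. By \eqref{eq:Q}, at most $\kappa(n/m)^h$ copies are not contained in a class. It is therefore enough to rule out copies inside a class.

The classes have weight at least $9/10$ and the wrong degrees are at most $1/10$. So any three or fewer vertices of $V_i$ have a common neighbour in $V_{i+1}$. In (a), it follows that $V_i$ contains no edge. In (c), suppose $u\to v\to w$ inside $V_i$, and let $z$ be a common neighbour. Both triangles $uvz$ and $vwz$ must be cyclic. This forces both $v\to z$ and $z\to v$, which is impossible. So no class contains a copy.

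The bound in (c) is attained asymptotically by balanced blow-ups of the directed $(k+1)$-cycle with independent parts.
\end{proof}

\end{document}
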